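\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage[shortlabels]{enumitem}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\F}{\mathbb F}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\M}{\mathcal M}
\newcommand{\cA}{\mathcal A}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\Hur}{Hur}
\DeclareMathOperator{\CHur}{CHur}
\DeclareMathOperator{\Conf}{Conf}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\str}{str}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Gal}{Gal}
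\DeclareMathOperator{\Surj}{Surj}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\cofib}{cofib}

\title[Secondary terms for every finite group]{Secondary terms for every finite group: counting $G$-extensions of $\F_q(t)$ beyond $X^{5/6}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that for every finite group $G$ and all large $q$ prime to $|G|$, the number of $\F_q$-points of a Hurwitz space of $G$-covers has a finite asymptotic expansion with error $O(X^{3/4+\epsilon})$, where $X=q^n$ and $n$ is the number of branch points. The corresponding statement holds for the count by discriminant in Malle's conjecture. For a single conjugacy class we obtain a two-term formula of the shape predicted by Roberts for cubic fields: the main term, a term of order $X^{5/6}$ up to logarithms, and a power-saving error. This applies to all Cohen--Lenstra moments.

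The proof constructs a higher-order stable homology of Hurwitz spaces below slope $1/2$, and deduces from it a linear recurrence for traces of Frobenius. We also show that an optimal stability slope below $1/2$ must be of the form $r/(2r+1)$.
\end{abstract}
\maketitle

\section{Introduction}

Ellenberg--Venkatesh--Westerland \cite{EVW16} showed that the leading term in the number of $G$-extensions of $\F_q(t)$ is controlled by the stable homology of Hurwitz spaces. Landesman--Levy \cite{LL24,LL25} proved stability for all finite groups and computed the stable homology. For large $q$, this gives the Cohen--Lenstra moments and the order of growth in Malle's conjecture.

Much less is known about the next term. Roberts \cite{Rob01} predicted a term of order $X^{5/6}$ in the number of cubic fields. This was proved in \cite{BST13,TT13} over $\Q$ and in \cite{Zha13,Kur25,Ahl25} over $\F_q(t)$, and there are analogues in degree four \cite{ST25,Cha}. For a general group, Ma \cite{Ma26} showed that a finite computation yields a stability slope as close as one likes to the optimal slope, and hence an upper bound for the remainder. He conjectures terms of order $X^{5/6}$ for $S_d$-fields and for certain Cohen--Lenstra moments. He also suggests that higher-order stability, which was not known for any Hurwitz space, could lead to an expansion of the counting function.

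In this paper we prove that such an expansion exists for every finite group. For large $q$ we show the following.
\begin{itemize}
\item The number of $G$-extensions with $n$ branch points is a finite sum $\sum_j P_j(n)\alpha_j^n$ with polynomials $P_j$, up to an error $O(q^{(3/4+\epsilon)n})$.
\item For a single conjugacy class, it is the sum of the main term, a term $q^{5n/6}\sum_jP_j(n)\zeta_j^n$ with $|\zeta_j|=1$, and an error $O(q^{(5/6-\delta)n})$.
\end{itemize}
Precise statements are in Section \ref{sec:arith}.

There are two obstacles. First, we do not know how to construct secondary stabilization maps for a general group. Second, Frobenius need not act on the cofibers of such maps. We deal with the first by constructing only the localization that the maps would define, through an induction over auxiliary algebras that do have periodicity elements. We deal with the second by letting Frobenius act on the algebra of covers of an annulus. A finiteness argument in twisted Hochschild homology then gives a linear recurrence, and it needs no action of Frobenius on the localization.

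Several ideas come from elsewhere. The use of cell attachments to study secondary stability is due to Galatius--Kupers--Randal-Williams \cite{GKRW19}. Randal-Williams \cite{RW25}, building on Palmieri \cite{Pal01}, proposed that higher-order stable homology is a Bousfield localization. For $E_2$-algebras in graded chain complexes over a field of positive characteristic, under standard connectivity assumptions, he proved that slopes have the form $r/(r+1)$. That theorem does not apply here, since the characteristic is zero and the Hurwitz algebra is $E_2$ only in a braided category. Hochschild homology is used for Lefschetz formulas in \cite{Lun12}, and gradings by Frobenius eigenvalues are used in \cite{CH22}.

\subsection{Main homological theorem}
Let $G$ be a finite group, let $c\subseteq G\setminus\{1\}$ be a nonempty union of conjugacy classes, and let $K$ be a field of characteristic zero. Let $A=\bigoplus_n C_*(\Hur^{G,c}_n,K)$ be the algebra of chains on the Hurwitz spaces. Put
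\[
s_r=\frac{r}{2r+1},\qquad r\ge0.
\]

\begin{theorem}\label{thm:main}
Let $0<s<1/2$ be different from all the $s_r$. There is a $\Z$-graded dg $A$-module $\Gamma$ with a map $\Gamma\to A$ such that
\begin{enumerate}[(a)]
\item for each $h$, the space $\bigoplus_{i\le sn+h}H_i(\Gamma_n)$, summed over all $n,i\in\Z$, is finite-dimensional;
\item $\Gamma\otimes^{\mathbf L}_AK\to K$ is a quasi-isomorphism.
\end{enumerate}
\end{theorem}

The cofiber of $\Gamma\to A$ agrees with $A$ below a line of slope $s$, and its Koszul complex is exact. It plays the role of the stable homology up to slope $s$. The same induction restricts the ordinary stability slope. Suppose that $c$ is a single conjugacy class generating $G$, and let $\CHur^{G,c}_n$ be the space of connected covers. Its stable rational homology vanishes in degrees $i\ge2$. We therefore say that it is \emph{stable with slope $\sigma$} if, for some $C$, we have $H_i(\CHur^{G,c}_n,\Q)=0$ whenever $2\le i<\sigma n-C$.

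\begin{theorem}\label{thm:slopes}
Let $c$ be a conjugacy class generating $G$.
\begin{enumerate}[(a)]
\item If $\CHur^{G,c}$ is stable with some slope greater than $s_r$, then it is stable with slope $s_{r+1}$. Hence its optimal slope is one of $\frac13,\frac25,\frac37,\ldots$, or is at least $\frac12$.
\item There are constants $C,d$ and $D>1$ such that $\dim H_i(\CHur^{G,c}_n,\Q)\le Cn^dD^{\,i-n/3}$ for all $i\ge2$.
\end{enumerate}
\end{theorem}

For example, the slope $4/11$ computed in \cite{Ma26} for $(\Z/3\Z)^2\rtimes\Z/4\Z$ improves to $2/5$ with no further computation.

\subsection{Arithmetic applications}\label{sec:arith}
Let $q$ be a prime power prime to $|G|$ such that $c$ is closed under $q$-th powers. Fix a compatible system of roots of unity in $\overline\F_q$. A continuous homomorphism $\varphi$ from the absolute Galois group of $\F_q(t)$ to $G$ has \emph{type $c$} if its local monodromy at each geometric branch point in $\mathbb A^1$ lies in $c$. Let $n(\varphi)$ be the number of these points.

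Fix a function $\ind\colon c\to\Z_{>0}$ invariant under conjugation and $q$-th powers, with minimum $a$. Let $m(\varphi)$ be the sum of $\ind$ over the $n(\varphi)$ local monodromies. If $G$ is a permutation group, $c=G\setminus\{1\}$ and $\ind$ is Malle's index, then $q^{m(\varphi)}$ is the norm of the discriminant over $\F_q[t]$, and Malle's exponent is $1/a$. Finally, fix a continuous homomorphism $\varphi_\infty$ from the decomposition group at $\infty$ to $G$. There are finitely many choices, and our results can be summed over them.

\begin{theorem}\label{thm:mero}
Let $N(m)$ be the number of surjective $\varphi$ of type $c$ that restrict to $\varphi_\infty$ and have $m(\varphi)=m$. Then $\sum_mN(m)z^m$ continues meromorphically to the disc
\[
|z|^a<\frac1{2|c|\,q^{3/4}}.
\]
In particular, if $q^\epsilon>2|c|$, there are finitely many polynomials $P_j$ and complex numbers $\alpha_j$ with
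\[
N(m)=\sum_jP_j(m)\alpha_j^m+O\big((q^m)^{(3/4+\epsilon)/a}\big).
\]
The same holds if we count only those $\varphi$ that remain surjective over $\overline\F_q(t)$.
\end{theorem}

For a single conjugacy class we can locate the first two terms.

\begin{theorem}\label{thm:secondary}
Let $c$ be a conjugacy class generating $G$, and let $q$ be sufficiently large in terms of $G$. Let $N(n)$ be the number of $\varphi$ of type $c$ that restrict to $\varphi_\infty$, are surjective over $\overline\F_q(t)$, and have $n(\varphi)=n$. Then there is $\delta>0$ such that
\[
N(n)=C_n(q^n-q^{n-1})+q^{5n/6}\sum_jP_j(n)\zeta_j^n+O\big(q^{(5/6-\delta)n}\big).
\]
Here $C_n$ is an eventually periodic sequence of integers, the sum is finite, $|\zeta_j|=1$, and the $P_j$ are polynomials whose degrees are bounded in terms of $G$. A formula of the same shape holds for $\#\CHur^{G,c}_n(\F_q)$.
\end{theorem}

\begin{corollary}\label{cor:CL}
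Let $H$ be a finite abelian group of odd order, and let $q$ be sufficiently large and prime to $2|H|$. Let $L=\F_q(t)(\sqrt f)$, where $f$ ranges over monic squarefree polynomials of degree $n$. Then
\[
\mathbb E\,\#\Surj(\Cl(\mathcal O_L),H)=\alpha_n+q^{-n/6}\sum_jP_j(n)\zeta_j^n+O\big(q^{-(1/6+\delta)n}\big),
\]
where $\alpha_n$ is the limiting moment of \cite{LL24} and $P_j,\zeta_j,\delta$ are as in Theorem \ref{thm:secondary}. If $q^\epsilon>2|H|$, then finitely many further terms reduce the error to $O(q^{(-1/4+\epsilon)n})$.
\end{corollary}

These are existence theorems. We do not compute the $P_j$ or the $\zeta_j$. They depend on $q$, as does $\delta$, and the secondary term may be zero. Indeed, \cite{Ma26} predicts that it is zero in Corollary \ref{cor:CL} when $3\nmid|H|$. We also do not exclude terms with exponents strictly between $3/4$ and $5/6$. Thus we obtain the general shape of the expansions conjectured in \cite{Ma26}, but not those conjectures in full.

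\section{Preliminaries}

\subsection{Hurwitz spaces and cobar-complexes}
The braid group $\Br_n$ acts on $c^n$ by the moves $(g,g')\mapsto(g',g'^{-1}gg')$. The space $\Hur_n=\Hur^{G,c}_n$ is the associated cover of $\Conf_n$, and $\CHur_n$ corresponds to the tuples that generate $G$.

Let $T$ be the tensor algebra on $Kc$, with the unshuffle coproduct for the braiding $g\otimes g'\mapsto-g'\otimes g'^{-1}gg'$. From now on $A$ denotes its cobar-complex. This is the free algebra on $T_{>0}$, with $T_n$ placed in degree $n$ and homological degree $n-1$. The complex $A_n$ is the Salvetti complex of $\Br_n$ with coefficients in $Kc^n$, so it computes $H_*(\Hur_n,K)$; see \cite{Sal94,ETW17} and \cite[Section 2.2]{Ma26}. In particular,
\begin{equation}\label{eq:betti}
\dim H_*(\Hur_n,K)\le(2|c|)^n.
\end{equation}
Salvetti resolutions are compatible with the inclusions of standard parabolic subgroups. Tensoring them with bar resolutions therefore gives a zigzag of quasi-isomorphisms of dg algebras between $A$ and $\bigoplus_nC_*(\Br_n,Kc^n)$.

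The word ``degree'' will always refer to $n$, and ``bidegree'' to $(n,i)$. Both $T$ and $A$ are also graded by $G$, through the product of a tuple. For a right $A$-module $X$, the Koszul complex $X\otimes T$ computes $X\otimes^{\mathbf L}_AK$. In this complex $T_n$ has bidegree $(n,n)$.

\subsection{Higher algebra}
Let $(g',m)\in G\times\Z$ act on $Kc$ by conjugation by $g'$ and the sign $(-1)^m$. The bosonization $K[G\times\Z]\ltimes T$ is an ordinary Hopf algebra. Its comodules are the $G\times\Z$-graded $T$-comodules, and its simple comodules are the one-dimensional ones $K_{g,n}$.

Let $\M$ be the ind-completion of the bounded derived $\infty$-category of finite-dimensional comodules. It is a presentable stable monoidal $\infty$-category, whose tensor product preserves colimits in each variable. It is generated by the compact invertible objects $K_{g,n}[i-n]$, which we call \emph{spheres of bidegree $(n,i)$}. Bidegrees add under tensor product. For $X\in\M$ we put
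\[
H_{n,i}(X)=\bigoplus_{g\in G}\big[K_{g,n}[i-n],X\big],\qquad H(X)=\bigoplus_{n,i}H_{n,i}(X).
\]
A \emph{class} in $X$ is a map from a sphere to $X$. Tensoring with a sphere on either side shifts $H(X)$. We also have $X\otimes K_{1,n}\cong K_{1,n}\otimes X$.

The cobar-complex computes the Ext algebra of the simple comodules. So by Morita theory \cite[Section 7.1.2]{HA}, $\M$ is the derived category of $G\times\Z$-graded right $A$-modules, and $H$ is homology. The unit $\one$ is the module $A$. The functor
\[
\omega(X)=X\otimes^{\mathbf L}_AK
\]
sends a complex of comodules to its underlying complex of vector spaces, suitably regraded. Hence it is monoidal.

Let $B$ be an associative algebra in $\M$. A left $B$-module is \emph{cellular} if it is built from $0$ by attaching a well-ordered sequence of cells $B\otimes\nu$, where the $\nu$ are spheres of nonnegative degree. We use the same language for right modules and, taking $B=\one$, for objects. An object that vanishes in negative degrees has a cell structure indexed by a basis of the homology of $\omega(X)$, namely its minimal resolution.

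\begin{definition}
An object of $\M$ is \emph{standard} if, for some $C$, it is cellular with at most $C^{n+1}$ cells of degree $n$, all satisfying $i\ge n-C$.
\end{definition}

Standard objects are closed under shifts and cofibers. The trivial module $K$ is standard, because $\omega(K)=T$.

\begin{lemma}\label{lem:CA}
The module $CA=\bigoplus_nC_*(\CHur_n,K)$ is standard.
\end{lemma}
\begin{proof}
For a subgroup $G'$, let $A'$ and $T'$ be the quotients of $A$ and $T$ obtained by killing the letters outside $G'$. The differential of the Koszul complex $A'\otimes T$ removes letters in $G'$ from a word, and conjugates the other letters by elements of $G'$. Filter by the length of the suffix that begins at the first letter outside $G'$. The graded pieces are sums of copies of $A'\otimes T'\simeq K$, one for each suffix. So the homology of $\omega(A')$ lies on the line $i=n$, and $A'$ is standard.

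The module $A'$ has a finite filtration according to the subgroup that a tuple generates. Its graded pieces are the analogues of $CA$ for the subgroups of $G'$. The lemma follows by induction on $|G'|$.
\end{proof}

\subsection{Homological stability from Landesman--Levy}
The following result is needed only for the statements about a single conjugacy class.

\begin{theorem}[{\cite[Theorems 1.4.1 and 1.4.2]{LL25}}]\label{thm:LL}
Let $c$ be a conjugacy class generating $G$. There are constants $I,J$ such that the following hold for $n>Ii+J$. Appending any $g\in c$ gives an isomorphism $H_i(\CHur_n,\Q)\to H_i(\CHur_{n+1},\Q)$. For each component $Z$ of $\CHur_n$, the map $H_i(Z,\Q)\to H_i(\Conf_n,\Q)$ is an isomorphism.
\end{theorem}

Recall that for $n\ge2$ the space $\Conf_n$ has the rational homology of a circle.

\section{Statements of generalized homological theorems}

Fix $r\ge0$ and a real number $s$ with $s_r<s<s_{r+1}$. The \emph{height} of a bidegree $(n,i)$ is $i-sn$.

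\begin{definition}
An object $X$ is \emph{small} if $H(X)$ is finite-dimensional below each height. A cellular module is \emph{sparse} if it has finitely many cells below each height.
\end{definition}

Standard objects are sparse, and the tensor product of a sparse object with a small object is small. Theorem \ref{thm:main} follows from the next statement by forgetting the $G$-grading.

\begin{theorem}\label{thm:local}
There is a small object $\Gamma\in\M$ with a map $\Gamma\to\one$ that becomes an equivalence after applying $\omega$.
\end{theorem}

We say that $X$ has a \emph{vanishing line of slope $\sigma$} if, for some $C$, we have $H_{n,i}(X)=0$ whenever $i<\sigma n-C$.

\begin{theorem}\label{thm:growth}
Let $X$ be a standard object.
\begin{enumerate}[(a)]
\item If $X$ has a vanishing line of slope greater than $s_r$, then it has one of slope $s_{r+1}$.
\item If $X$ has a vanishing line of positive slope, then there is $d$ such that, for each sufficiently small $x>0$,
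\[
\sum_i\dim H_{n,i}(X)\,x^{\,i-n/3}=O(n^d).
\]
\end{enumerate}
\end{theorem}

\begin{proof}[Proof of Theorem \ref{thm:slopes}]
An element $g\in c$ is a class of bidegree $(1,0)$ in $\one$. The object $X=CA\otimes\cofib(g)$ is the cofiber of appending $g$. It is standard by Lemma \ref{lem:CA}, and it has a vanishing line of positive slope by Theorem \ref{thm:LL}. If $\CHur$ is stable with slope $\sigma$, then $X$ has a vanishing line of slope $\sigma$. In the other direction, let $i\ge2$. Then $H_i(\CHur_n,K)$ vanishes for large $n$, so the long exact sequence gives
\[
\dim H_i(\CHur_n,K)\le\sum_{j\ge1}\dim H_{n+j,\,i+1}(X).
\]
Both parts now follow from Theorem \ref{thm:growth}, with $D=1/x$.
\end{proof}

\section{Killing classes in algebras}

Both theorems of the previous section are proved by an induction over algebras in $\M$. This section sets up the induction.

\subsection{Admissible algebras}
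The \emph{defect} of a bidegree $(n,i)$ is $n-2i$. It is additive, and suspension lowers it by two. A class is \emph{eligible} if it has degree $n\ge1$ and defect at most $1$. Eligible classes are of two kinds:
\begin{itemize}
\item those of negative height, which have bidegree $(2j+1,j)$ with $0\le j\le r$;
\item those of positive height, which satisfy $i\ge s_{r+1}n$.
\end{itemize}

\begin{definition}
An algebra $B$ in $\M$ is \emph{admissible} if its underlying object is obtained from the unit by attaching cells of degree at least $1$ and defect at most $-1$, with at most $C^n$ cells of degree $n$ for some $C$. It is \emph{saturated} if, in addition, every eligible class of positive height in $B$ is zero.
\end{definition}

The unit is admissible. An admissible algebra has $H_{0,*}(B)=K$, and no homology in negative degrees.

Let $y\colon\nu\to B$ be an eligible class in an admissible algebra. Let $B\langle y\rangle$ be the pushout of algebras $\one\leftarrow\operatorname{Free}(\nu)\to B$, where the left map sends $\nu$ to zero and the right map is given by $y$. Let $J_y$ be the fiber of $B\to B\langle y\rangle$, which is a $B$-bimodule. The usual filtration of such a pushout \cite[proof of Lemma 6.2]{SS00} gives an increasing filtration of $J_y$ with graded pieces
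\begin{equation}\label{eq:J}
B\otimes\nu\otimes B\otimes(\nu[1]\otimes B)^{\otimes j},\qquad j\ge0.
\end{equation}
The first piece maps to $B$ by multiplication.

The sphere $\nu[1]$ has defect at most $-1$, so $B\langle y\rangle$ is admissible. As a right $B$-module, $J_y$ is cellular. Its first cell is $\nu\otimes B$, which maps to $B$ by left multiplication by $y$. Every other cell has larger degree and smaller defect than $\nu$. The same description holds as a left module. In degrees less than that of $y$, the homology of $B\langle y\rangle$ is $H(B)$. In the degree of $y$ it is $H(B)/Ky$, provided that $y\ne0$.

\begin{lemma}\label{lem:sat}
Every admissible algebra $B$ maps to a saturated algebra $B^{\mathrm{sat}}$ with the following properties. The fiber $J$ of $B\to B^{\mathrm{sat}}$ is cellular as a left $B$-module, with at most $C^n$ cells of degree $n$, all satisfying $n\ge1$ and $i\ge s_{r+1}n$. If $B$ has no nonzero eligible class of positive height in degrees $\le n$, then $J$ vanishes in degrees $\le n$.
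\end{lemma}
\begin{proof}
For $n=1,2,\ldots$ in turn, kill a basis of the eligible classes of positive height and degree $n$, and take the colimit. Everything except the exponential bound follows from \eqref{eq:J}.

Let $P(u)$ count the cells of $B$ by degree, including the unit. Let $Q(u)$ be the Poincar\'e series of $H(A)$ by degree, and let $v(u)=\sum v_nu^n$ count the classes that are killed. Killing a class of degree $n$ subtracts $u^n$ from $1/P$. So the cells of $B^{\mathrm{sat}}$ are counted by $P/(1-vP)$, and its cells as a left $B$-module by $1/(1-vP)$. Moreover $v_n$ is at most the coefficient of $u^n$ in $QP/(1-v_{<n}P)$. The series $\tilde v$ defined by equality in this recursion dominates $v$, and it satisfies
\[
1+2\tilde v=\frac{QP}{1-\tilde vP},\qquad \tilde v(0)=0.
\]
By the implicit function theorem, $\tilde v$ has positive radius of convergence.
\end{proof}

\begin{lemma}\label{lem:induction}
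Let $\mathcal P$ be a property of admissible algebras. Suppose that $\mathcal P(B^{\mathrm{sat}})$ implies $\mathcal P(B)$. Suppose also that a saturated algebra $B$ has $\mathcal P$ whenever $B\langle y\rangle$ has $\mathcal P$ for every nonzero eligible class $y$. Then every admissible algebra has $\mathcal P$.
\end{lemma}
\begin{proof}
For saturated $B$, induct on the vector $(\dim H_{2j+1,j}(B))_{0\le j\le r}$ in lexicographic order. A nonzero eligible class $y$ has bidegree $(2j+1,j)$ with $j\le r$. Passing from $B$ to $B\langle y\rangle^{\mathrm{sat}}$ lowers the $j$-th entry and does not change the earlier ones.
\end{proof}

\subsection{The eligible class of largest degree}
The key observation is that an eligible class of largest degree is either a zero divisor in a strong sense, or behaves like a regular element.

\begin{proposition}\label{prop:key}
Let $B$ be saturated. Then one of the following holds.
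\begin{enumerate}[(i)]
\item $H(B)=K$.
\item There are nonzero eligible classes $y,y'$ such that $J_y\otimes_BJ_{y'}\to B$ is null as a map of right $B$-modules.
\item There is a nonzero eligible class $y\colon\nu\to B$ and a retraction of right $B$-modules $J_y\to\nu\otimes B$ onto the first cell, whose composite with $y\colon\nu\otimes B\to B$ is the canonical map $J_y\to B$.
\end{enumerate}
\end{proposition}
\begin{proof}
Suppose that $H(B)\ne K$, and let $n$ be the least positive degree in which $H(B)$ is nonzero. Apply $\omega$ to the cofiber sequence of $A$-modules $B_{\ge n}\to B\to K$. This gives an exact sequence
\[
H_{n,i+1}(T)\longrightarrow H_{n,i}(B)\longrightarrow H_{n,i}(\omega B).
\]
So a nonzero class of degree $n$ has $i=n-1$ or has defect at most $-1$. In either case it is eligible.

Since $B$ is saturated, we can choose a nonzero eligible class $y\colon\nu\to B$ of largest degree. Let $\mu$ be any sphere of larger degree than $\nu$ and of defect at most $1$. Then $[\mu[j],B]=0$ for all $j\ge0$. Consequently:
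\begin{itemize}
\item[($*$)] if all cells of a cellular right $B$-module have larger degree than $\nu$ and defect at most $1$, then its space of maps to $B$ is contractible.
\end{itemize}

Suppose first that $yy'=0$ for some nonzero eligible class $y'\colon\nu'\to B$. The right module $J_y\otimes_BJ_{y'}$ is cellular, and its cells are products of a cell of $J_y$ with a cell of $J_{y'}$. The first cell $\nu\otimes\nu'\otimes B$ maps to $B$ by $yy'=0$, so the map to $B$ factors through the quotient by this cell. Every other cell has larger degree than $\nu$ and defect at most $1+1-1=1$. By ($*$) the map is null, which is (ii).

Suppose now that there is no such $y'$. We extend the identity of $\nu\otimes B$ over $J_y$ one cell at a time. Assume that a retraction $\rho\colon J'\to\nu\otimes B$ has been defined on an initial segment $J'$, and that the next cell is attached along $\alpha\colon\mu[-1]\to J'$. The obstruction $\rho\alpha\colon\mu[-1]\to\nu\otimes B$ is a class $y'$ in $B$ of positive degree. The defect of $\mu$ is less than that of $\nu$, so the defect of $y'$ is at most $-1+2=1$. Thus $y'$ is eligible.

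The map $y\rho$ and the canonical map $J'\to B$ agree on the first cell, so they are homotopic by ($*$). The canonical map extends over the next cell. Hence $yy'=y\rho\alpha=0$, and so $y'=0$ by assumption. The retraction therefore extends over all of $J_y$, and one more application of ($*$) gives (iii).
\end{proof}

This proposition is the source of the restriction $s<1/2$. It rests on the fact that a class of defect $1$, multiplied by a cell of defect $-1$, lies on the line of slope $1/2$.

\section{Proof of homological theorems}

\subsection{Construction of the localization}
Let $\mathcal K\subseteq\M$ be the localizing subcategory generated by the small objects. It is closed under tensoring with spheres, and hence with all objects. Each $X$ lies in a functorial cofiber sequence
\[
\Gamma X\longrightarrow X\longrightarrow\Phi X,
\]
characterized by $\Gamma X\in\mathcal K$ and $\Phi X\in\mathcal K^\perp$. If $X$ is a left $B$-module, then $B\otimes\Gamma X\in\mathcal K$. So the action induces unique maps $B\otimes\Gamma X\to\Gamma X$ and $B\otimes\Phi X\to\Phi X$, which are associative and unital up to homotopy.

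Call $X$ \emph{tame} if $\Gamma X$ is small and $\omega\Phi X=0$. Small objects are tame, and tame objects are closed under shifts, cofibers and retracts.

\begin{proof}[Proof of Theorem \ref{thm:local}]
We must show that $\one$ is tame. We apply Lemma \ref{lem:induction} to the property that every sparse left $B$-module $X$ is tame.

\emph{Saturation.} Suppose that $B^{\mathrm{sat}}$ has the property, and let $J$ be as in Lemma \ref{lem:sat}. Let $X_j$ be the cofiber of $J^{\otimes_Bj}\otimes_BX\to X$. The source vanishes in degrees less than $j$, so $X=\lim X_j$. The layers of this tower are
\[
L_j=B^{\mathrm{sat}}\otimes_BJ^{\otimes_Bj}\otimes_BX.
\]
A cell of $J$ of degree $n\ge1$ has height at least $(s_{r+1}-s)n$. So $\bigoplus_jL_j$ is a sparse $B^{\mathrm{sat}}$-module, and it is tame. Each finite partial sum is a retract of it. Hence every $L_j$ is tame, and $\bigoplus_jH(\Gamma L_j)$ is finite-dimensional below each height.

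It follows that the tower $H(\Gamma X_j)$ is eventually constant below each height, and that $\lim\Gamma X_j$ is small. Since $\lim\Phi X_j\in\mathcal K^\perp$, we have $\Gamma X=\lim\Gamma X_j$. By the Koszul complex, $\omega$ preserves lower bounds on height and on degree. So in any fixed bidegree and for large $j$, the objects $\omega\Gamma X$, $\omega\Gamma X_j$, $\omega X_j$ and $\omega X$ have the same homology. Thus $X$ is tame.

Now let $B$ be saturated, and suppose that $B\langle y\rangle$ has the property for every nonzero eligible $y$. We go through the cases of Proposition \ref{prop:key}.

\emph{Case} (i). Every sparse $B$-module is small.

\emph{Case} (ii). The map $J_y\otimes_BJ_{y'}\otimes_BX\to X$ is null, so $X$ is a retract of its cofiber. This cofiber is an extension of $B\langle y'\rangle\otimes_BX$ by $B\langle y\rangle\otimes_BJ_{y'}\otimes_BX$. These are sparse modules over $B\langle y'\rangle$ and $B\langle y\rangle$, so they are tame.

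\emph{Case} (iii). Multiplication by $y$ factors as
\begin{equation}\label{eq:factor}
\nu\otimes X\longrightarrow J_y\otimes_BX\longrightarrow X.
\end{equation}
The first map is split injective, and the second has the tame cofiber $B\langle y\rangle\otimes_BX$. Applying $\omega\Phi$ shows that $y$ acts injectively on the homology of $\omega\Phi X$. But $\omega(y)=0$, because $y$ has defect $1$ and $B$ has no cell of that defect. Since $\omega$ is monoidal, $y$ acts by zero. Hence $\omega\Phi X=0$.

Applying $\Gamma$ to \eqref{eq:factor} shows that the kernel of $y$ on $H(\Gamma X)$ is finite-dimensional below each height. We claim that $y$ acts locally nilpotently on $H(\Gamma X)$. If $N$ is small, then so is $B\otimes N$. As $y$ has negative height, the telescope of left multiplication by $y$ on $B\otimes N$ vanishes. The same then holds for every $N\in\mathcal K$. The claim follows because $H(B\otimes\Gamma X)\to H(\Gamma X)$ is surjective and commutes with $y$.

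Finally, $y^j$ embeds $\ker y^{j+1}/\ker y^j$ in $\ker y$, and it lowers height by a fixed positive multiple of $j$. So $\Gamma X$ is small.
\end{proof}

\subsection{Slopes and Betti numbers}
\begin{proof}[Proof of Theorem \ref{thm:growth}]
For $Y\in\M$ put $M(Y)=\bigoplus_{g\in G}H(X\otimes K_{g,0}\otimes Y)$. Tensoring $Y$ with a sphere on either side shifts $M(Y)$. In particular, a class $y$ in $B$ acts on $M(B)$. If $Y$ is a cellular left $B$-module, then $M(Y)$ is bounded in each bidegree by the sum of the shifts of $M(B)$ by the cells of $Y$. The constructions of the previous proof give the following bounds.
\begin{itemize}
\item $M(B)$ is bounded by the shifts of $M(B^{\mathrm{sat}})$ by the cells of $\bigoplus_jJ^{\otimes_Bj}$.
\item In case (i), $M(B)$ is bounded by $|G|$ copies of the cells of $X$.
\item In case (ii), $M(B)$ is bounded by $M(B\langle y'\rangle)$ together with the shifts of $M(B\langle y\rangle)$ by the cells of $J_{y'}$. These cells satisfy $2i\ge n-1$.
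\item In case (iii), the kernel of $y$ on $M(B)$ is bounded by a fixed shift of $M(B\langle y\rangle)$, by \eqref{eq:factor}. The cokernel of $y$ is bounded by $M(B\langle y\rangle)$, because $J_y\to B$ factors through $y$.
\end{itemize}
Also, if $X$ has a vanishing line of slope $\sigma\le1/2$, then so does $M(B)$, since the cells of $B$ satisfy $i\ge n/2$.

For (a), apply Lemma \ref{lem:induction} to the property that $M(B)$ has a vanishing line of slope $s_{r+1}$. Only case (iii) needs comment. There $y$ has slope at most $s_r$, so it acts locally nilpotently on $M(B)$. Some power of $y$ thus takes any nonzero element to a nonzero element of the kernel, and it does not increase $i-s_{r+1}n$.

For (b), take $r=1$ and put $\|B\|_n=\sum_i\dim M_{n,i}(B)\,x^{\,i-n/3}$. Apply Lemma \ref{lem:induction} to the property that, for some $d$ and each sufficiently small $x$, we have $\|B\|_n=O(n^d)$. Give a cell of bidegree $(n,i)$ the weight $x^{i-n/3}$. The number of cells grows at most exponentially. So for small $x$ the cells of $X$ and of $J_{y'}$ have finite total weight. The cells of $J$ satisfy $n\ge1$ and $i\ge2n/5$, so for small $x$ their total weight is less than $1$. This settles saturation and cases (i) and (ii).

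In case (iii), $y$ has bidegree $(1,0)$ or $(3,1)$. If it is $(1,0)$, then $y$ acts locally nilpotently, and the bound on the kernel gives
\[
\|B\|_n\ll\sum_{j\ge1}x^{j/3}\|B\langle y\rangle\|_{n+j}.
\]
If it is $(3,1)$, the bound on the cokernel gives $\|B\|_n\le\sum_{j\ge0}\|B\langle y\rangle\|_{n-3j}$, which raises $d$ by at most one. Taking $B=\one$ proves both parts.
\end{proof}

\section{Frobenius and the annulus}

We return to the notation of Section \ref{sec:arith}. Let $K=\overline\Q_\ell$ for a prime $\ell\nmid q$, and fix an isomorphism $K\cong\C$. Frobenius respects the concatenation product on chains only up to an associator. In this section we enlarge $A$ to an algebra on which it acts strictly.

\subsection{Covers of an annulus}
Let $E$ be the algebra of functions $G\to K$, with idempotents $e_\gamma$. Let $\cA=E\otimes A$, with $e_\gamma b=be_{\gamma g}$ for $b\in A$ of $G$-degree $g$. This is a tensor algebra over $E$, and $\M$ is the derived category of $\Z$-graded right $\cA$-modules.

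Let $\Br_{1,n}\subseteq\Br_{n+1}$ be the subgroup of braids whose first strand ends in the first position. It is the braid group of $n$ points in an annulus. Substituting a braid for the first strand defines homomorphisms
\begin{equation}\label{eq:cable}
\Br_j\times\Br_{1,n}\longrightarrow\Br_{j+n},\qquad \Br_{1,j}\times\Br_{1,n}\longrightarrow\Br_{1,j+n}.
\end{equation}
Let $\Pi_n$ be the fundamental groupoid of the annulus with $n$ punctures, with one base point on each boundary circle. Let $S_n$ be the finite set of functors $\Pi_n\to G$ that send the loops around the punctures into $c$. Put
\[
\T=E\oplus\bigoplus_{n\ge1}C_*(\Br_{1,n},KS_n),\qquad X=\bigoplus_{n\ge1}C_*(\Br_n,Kc^n).
\]
Gluing annuli makes $\T$ a dg algebra. The product is zero unless the monodromies on the glued circles agree, and the $e_\gamma$ record these monodromies. Gluing an annulus around a disc makes $X$ a right $\T$-module. Both are graded by $n$ and by the total index $m\ge an$.

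Placing a disc inside the annulus, with trivial monodromy along a radial arc, gives a map of algebras $\cA\to\T$ up to homotopy.

\begin{lemma}\label{lem:standard}
As right $\cA$-modules, $X$ and $\T$ are standard.
\end{lemma}
\begin{proof}
The module $X$ is the fiber of $A\to K$. The group $\Br_{1,n}$ is the Artin group of type $B_n$, whose Salvetti complex has one cell for each subset of $\{0,1,\ldots,n-1\}$. Sort the subsets by the least element $j$ that they omit, with $j=n$ for the full set. The sum of these complexes over $n\ge0$ is then a free right $\cA$-module, with $|G|^2|c|^j$ generators in bidegree $(j,j)$. It contains $\T$, and the quotient is a finite sum of trivial modules in degree zero.
\end{proof}

\subsection{The action of Frobenius}
We recall the action of $\Gal(\overline\Q/\Q)$ on profinite braid groups, due to Drinfeld and Ihara \cite{Dri91,IM95}. An element with Grothendieck--Teichm\"uller parameters $(\chi,f)$ acts by
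\[
\sigma_j\longmapsto f(y_j,\sigma_j^2)^{-1}\sigma_j^{\chi}f(y_j,\sigma_j^2),\qquad y_j=\sigma_{j-1}\cdots\sigma_1\sigma_1\cdots\sigma_{j-1}.
\]
This is the natural action on the geometric fundamental group of $\Conf_n$ at a tangential base point. It is also the restriction, to the bracketings $((12)3)\cdots$, of an action on the profinite operad of parenthesized braids; see \cite{Hor17}. In particular, it commutes with the maps \eqref{eq:cable} and with the deletion of a strand.

The groupoid $\Pi_n$ consists of the braids on $n+2$ strands that become trivial after deleting a distinguished strand, which starts and ends in position $2$ or $n+2$. The fundamental group of a disc with $n$ punctures lies in $\Br_{n+1}$ in the same way. The gluing maps between these groupoids are given by \eqref{eq:cable}, and the braid groups act on them by conjugation. So all of this structure is Galois equivariant after profinite completion.

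The homomorphism $\varphi_\infty$ is determined by the image $\gamma$ of a generator of tame inertia and the image $h$ of Frobenius at the tangential base point at $\infty$. Choose a lift of the geometric Frobenius of $\F_q$ to $\Gal(\overline\Q/\Q)$. It acts on the sets $S_n$ and $c^n$, because $c$ is closed under $q$-th powers. Let $F$ be this action, twisted by conjugation by $h$. Replace the chains in $\T$ and $X$ by the continuous $\Z_\ell$-chains of the profinite completions, tensored with $K$. This does not change their homology, because braid groups and their subgroups of finite index are good and have finite classifying spaces. Then $F$ is an automorphism of the pair $(\T,X)$, and it fixes $e_\gamma$.

The homomorphisms $\varphi$ of type $c$ that restrict to $\varphi_\infty$, surjective or not, are the $\F_q$-points of the $h$-twist of the pointed Hurwitz scheme with boundary monodromy $\gamma$. This scheme is smooth of dimension $n$. Its homology over $\overline\F_q$ agrees equivariantly with its homology over $\overline\Q$, by the comparison in \cite[Section 7]{EVW16}. The Grothendieck--Lefschetz formula gives, for $n\ge1$,
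\begin{equation}\label{eq:GL}
\#\{\varphi: n(\varphi)=n,\ m(\varphi)=m\}=q^n\str\big(Fe_\gamma\mid H_*(X_{n,m})\big),
\end{equation}
where $\str$ is the alternating trace. By Deligne's bounds,
\begin{equation}\label{eq:deligne}
|\xi|\le q^{-i/2}\quad\text{for every eigenvalue $\xi$ of $F$ on }H_i(X).
\end{equation}

\begin{lemma}\label{lem:graded}
Up to quasi-isomorphism, we may assume that $\T$ and $X$ are finite-dimensional in each degree, that $\T_0=E$, and that $\cA\to\T$ is a map of dg algebras. We may also assume that $\T$ and $X$ have a further grading by $K^\times$ that induces the decomposition of their homology into generalized eigenspaces of $F$.
\end{lemma}
\begin{proof}
Let $\mathcal E$ be the algebra of functions on $\Z$ spanned by the $t\mapsto t^j\xi^t$, graded by $\xi\in K^\times$. For a vector space $W$ with an automorphism $F$, let $\Z$ act on $W\otimes\mathcal E$ by $\psi(t)\mapsto F^{-1}\psi(t+1)$. Suppose that $W$ is finite-dimensional. Then $H^1(\Z,W\otimes\mathcal E)=0$. Moreover, evaluation at $0$ identifies the $\xi$-part of $H^0(\Z,W\otimes\mathcal E)$ with the generalized $\xi$-eigenspace of $W$.

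It follows that the two-term cochain algebra $C^*(\Z,\T\otimes\mathcal E)$ is a $K^\times$-graded dg algebra containing $E$, and that evaluation at $0$ maps it quasi-isomorphically to $\T$. The same applies to $X$. The algebra $E$ is separable with an $F$-invariant separability idempotent, and homology is finite-dimensional in each degree. So we can replace the graded algebra and module by their minimal free models over $E$, built one degree at a time. The map from $\cA$ lifts, because $\cA$ is cofibrant over $E$.
\end{proof}

The image of $\cA$ in $\T$ need not be homogeneous for the new grading.

\section{A linear recurrence for traces of Frobenius}

Let $R=K[K^\times][w]$, where $K[K^\times]$ is the group ring with basis $[\xi]$ and $w$ is a variable. For a homogeneous element $x$ of $\T$ or $X$ with degree $n$, total index $m$ and eigenvalue $\xi$, put
\[
\theta(x)=[\xi]\,w^{m-an}u^n\,x.
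\]
This extends to an $R[u]$-linear endomorphism of the dg algebra $\T\otimes R[u]$, and to a compatible endomorphism of $X\otimes R[u]$. Put
\[
Z=\sum_n\str(\theta e_\gamma\mid X_n)\in R[[u]].
\]

\begin{proposition}\label{prop:rec}
There are $f\in1+uR[u]$ and a constant $C$ such that every $[\xi]$ occurring in the coefficient of $u^L$ in $fZ$ satisfies $|\xi|\le Cq^{-sL/2}$.
\end{proposition}
\begin{proof}
Let $\Gamma\to\one$ be as in Theorem \ref{thm:local}, with cofiber $\Phi$. The functor $-\otimes\Gamma$ preserves colimits and is linear over graded chain complexes. So it is given by a cofibrant graded $\cA$-bimodule $\underline\Gamma$, with a map to $\cA$. Put
\[
N=\T\otimes_{\cA}\underline\Gamma,\qquad X'=X\otimes_\T N=X\otimes_{\cA}\underline\Gamma,
\]
and let $\pi\colon N\to\T$ and $\rho\colon X'\to X$ be the induced maps. By Lemma \ref{lem:standard}, both $N$ and $X'$ are small. Let $N'$ be the cone of $\pi$.

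\emph{Step 1: the polynomial $f$.} Let $W$ be a graded $(\T,\cA)$-bimodule. Make $W\otimes R[u]$ an $\cA$-bimodule by letting $\cA$ act on the left through $\theta$. Let $\mathsf C(W)$ be the degree zero part of its Hochschild complex, computed with the Koszul resolution of $\cA$. As a graded module,
\[
\mathsf C(W)=\bigoplus_{j\ge0}\big(W_{-j}\otimes T_j\otimes R[u]\big)_E,
\]
where $T_j$ has homological degree $j$ and the subscript denotes coinvariants for the two actions of $E$. Taking these coinvariants is exact, and it gives a direct summand.

Filter $\mathsf C(N')$ by $j$. Since $N$ is small, the homology of the $j$-th graded piece is finitely generated and projective over $R[u]$ in each homological degree, and it vanishes in homological degrees below $(1-s)j-C$. The ring $R[u]$ is coherent, being a filtered union of Noetherian rings along flat maps. Hence $H_0\mathsf C(N')$ is a finitely generated $R[u]$-module.

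Modulo $u$, the left action of $\cA_{>0}$ is zero. So $\mathsf C(N')/u$ is a direct summand of the Koszul complex of $N'$ tensored with $R$. This complex is acyclic, because $\omega(N')=\omega(\T)\otimes\omega(\Phi)=0$. Thus $u$ acts surjectively on $H_0\mathsf C(N')$. By Nakayama's lemma, this module is killed by some $f\in1+uR[u]$.

The element $e_\gamma$ is a cycle in $\mathsf C(\T)$. By the long exact sequence, $fe_\gamma$ is the image of a cycle $\phi=\sum_j\phi_j$ in $\mathsf C(N)$. We regard $\phi_0$ as an element of $N_0\otimes R[u]$. Then $\pi(\phi_0)\equiv fe_\gamma$ in $E$-coinvariants, and $d\phi_0$ is a finite sum of graded twisted commutators
\begin{equation}\label{eq:comm}
\beta b\mp\theta(b)\beta,\qquad b\in\cA_j,\quad\beta\in N_{-j}\otimes R[u].
\end{equation}
Choose $M$ that bounds all these $j$, as well as the $u$-degrees of $\phi_0$ and of the $\beta$.

\emph{Step 2: traces.} For an $\cA$-linear map $\tau\colon X'\to X$, not necessarily a chain map, and for $\beta\in N_0\otimes R[u]$, put
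\[
\Tr_\tau(\beta)=\sum_n\str\big(x\mapsto\tau(\theta(x)\otimes\beta)\mid X_n\big),
\]
with the Koszul sign rule. Then $\Tr_\tau$ vanishes on the elements \eqref{eq:comm}, because $\tau$ is $\cA$-linear, $\theta(xb)=\theta(x)\theta(b)$, and the trace is cyclic. It follows that
\[
\Tr_\rho(\phi_0)=fZ,\qquad \Tr_{[d,\tau]}(\phi_0)=\pm\Tr_\tau(d\phi_0)=0.
\]
For the coefficient of $u^L$, these identities involve $X$ and $X'$ only in degrees between $n_0=L-2M$ and $L$. They therefore hold for maps $\tau$ defined only on $X'_{\ge n_0}$.

\emph{Step 3: the size of the eigenvalues.} Since $X'$ is small, the homology of $X'_{\ge n_0}$ lies in homological degrees $i\ge i_0$, where $i_0=sn_0-C$ and $C$ is independent of $L$. As a graded module, $X'_{\ge n_0}$ is a submodule of a projective module over a tensor algebra, so it is projective. It is bounded below in degree, so it is cofibrant.

Let $\Lambda\ge1$ bound $|\xi|$ for the eigenvalues occurring in $\T_{\le2M}$. Let $Y\subseteq X_{\ge n_0}$ be spanned by the elements of degree greater than $L$, and by the homogeneous elements of degree $n\le L$ with
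\[
|\xi|\le\Lambda^{n-n_0}q^{-i_0/2}.
\]
The eigenvalues in $E$ are roots of unity, so $Y$ is a dg $\T$-submodule. By \eqref{eq:deligne}, the homology of $X_{\ge n_0}/Y$ lies in homological degrees $i<i_0$. The algebra $\cA$ is concentrated in nonnegative homological degrees, so the composite
\[
X'_{\ge n_0}\xrightarrow{\ \rho\ }X_{\ge n_0}\longrightarrow X_{\ge n_0}/Y
\]
is null-homotopic. Lift a null-homotopy to an $\cA$-linear map $\tau\colon X'_{\ge n_0}\to X_{\ge n_0}$. Then $\rho_1=\rho-[d,\tau]$ has image in $Y$.

By Step 2, the series $fZ$ and $\Tr_{\rho_1}(\phi_0)$ have the same coefficient of $u^L$. The latter is a sum of traces of operators with image in $Y\otimes R[u]$, so it can be computed on $Y$. There $\theta$ contributes only those $[\xi]$ with $|\xi|\le\Lambda^{2M}q^{-i_0/2}$. The element $\phi_0$ involves finitely many $[\xi]$, independently of $L$, and $\rho_1$ is defined over $K$. This proves the proposition.
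\end{proof}

\section{Applications to counting \texorpdfstring{$G$}{G}-extensions}

\begin{proof}[Proof of Theorem \ref{thm:mero}]
The series $Z$ can be computed on homology. By \eqref{eq:betti}, the coefficient of $u^L$ in $fZ$ is a linear combination of monomials $[\xi]w^j$ whose coefficients have total absolute value $O((2|c|)^L)$. Specialize $[\xi]\mapsto\xi$. By Proposition \ref{prop:rec}, $fZ$ then converges for $|w|\le1$ and $|u|<q^{s/2}/(2|c|)$.

Now set $w=z$ and $u=qz^a$. By \eqref{eq:GL}, $Z$ becomes $\sum_\varphi z^{m(\varphi)}$ up to its constant term, where $\varphi$ runs over all homomorphisms of type $c$ that restrict to $\varphi_\infty$. Also $f$ becomes a polynomial in $z$ with constant term $1$. So this series is meromorphic for $|z|^a<q^{s/2-1}/(2|c|)$. Letting $s\to1/2$ gives the stated disc.

The surjective homomorphisms are counted by M\"obius inversion over the subgroups $G'$ that contain the image of $\varphi_\infty$. Replacing $(G,c)$ by $(G',c\cap G')$ does not shrink the disc. For surjectivity over $\overline\F_q(t)$, we invert instead over the subgroups $G'$ that contain $\gamma$ and are normalized by $h$. The $\varphi$ with geometric image in $G'$ are exactly the homomorphisms to $\langle G',h\rangle$ of type $c\cap G'$. In both cases the expansion of $N(m)$ follows by subtracting the principal parts at the finitely many poles in a slightly smaller disc.
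\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:secondary}]
Let $C_n$ be the number of components of $\CHur_n$ that have boundary monodromy $\gamma$ and are fixed by $F$. By Theorem \ref{thm:LL}, $C_n$ is bounded, and for large $n$ the groups $H_0$ and $H_1$ contribute $C_n(q^n-q^{n-1})$ to the trace formula. By Theorem \ref{thm:slopes}, the groups $H_i$ with $i\ge2$ vanish unless $i\ge n/3-C$, and they have dimension at most $Cn^dD^{i-n/3}$. So if $q>D^2$, then \eqref{eq:deligne} gives
\begin{equation}\label{eq:remainder}
N(n)-C_n(q^n-q^{n-1})=O(n^dq^{5n/6}).
\end{equation}

Assume also that $q>(2|c|)^{12}$. By Theorem \ref{thm:mero} with $\ind=1$, the series $\sum N(n)z^n$ is meromorphic on a disc of radius greater than $q^{-5/6}$. Together with \eqref{eq:remainder}, this shows that $\sum C_nz^n$ continues meromorphically beyond the unit disc. Its coefficients take finitely many values, so they are eventually periodic by Szeg\H{o}'s theorem.

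The generating series of the left side of \eqref{eq:remainder} is therefore meromorphic on a disc of radius greater than $q^{-5/6}$. By \eqref{eq:remainder}, it has no poles with $|z|<q^{-5/6}$, and its poles on the circle $|z|=q^{-5/6}$ have order at most $d+1$. Subtracting their principal parts gives the formula. Summing over $\gamma$ with $h=1$ gives the statement for $\#\CHur_n(\F_q)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:CL}]
Let $G=H\rtimes\Z/2\Z$, and let $c$ be the class of involutions. We use class field theory as in \cite[Section 8]{EVW16}. For even $n$, the sum of $\#\Surj(\Cl(\mathcal O_L),H)$ over $f$ is $N(n)/|H|$, where $\varphi_\infty$ is trivial. For odd $n$ it is $N(n)$, where $\varphi_\infty$ is the quadratic character given by $\sqrt t$, with values in the subgroup generated by a fixed involution. Each of these counts vanishes for the other parity. Add them, divide by the number $q^n-q^{n-1}$ of polynomials $f$, and apply Theorems \ref{thm:secondary} and \ref{thm:mero}. The eventually periodic main term must equal the limit $\alpha_n$ computed in \cite{LL24}.
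\end{proof}

\begin{thebibliography}{GKRW19}
\bibitem[Ahl25]{Ahl25} V. Ahlquist, \emph{On the counting function of cubic function fields}, arXiv:2504.12160.
\bibitem[BST13]{BST13} M. Bhargava, A. Shankar and J. Tsimerman, \emph{On the Davenport--Heilbronn theorems and second order terms}, Invent. Math. 193 (2013).
\bibitem[Cha]{Cha} K. Chang, \emph{Hurwitz spaces, Nichols algebras, and Igusa zeta functions}, preprint.
\bibitem[CH22]{CH22} J. Cirici and G. Horel, \emph{\'Etale cohomology, purity and formality with torsion coefficients}, J. Topol. 15 (2022).
\bibitem[Dri91]{Dri91} V. Drinfeld, \emph{On quasitriangular quasi-Hopf algebras and a group closely connected with $\Gal(\overline\Q/\Q)$}, Leningrad Math. J. 2 (1991).
\bibitem[ETW17]{ETW17} J. Ellenberg, T. Tran and C. Westerland, \emph{Fox--Neuwirth--Fuks cells, quantum shuffle algebras, and Malle's conjecture for function fields}, arXiv:1701.04541.
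\bibitem[EVW16]{EVW16} J. Ellenberg, A. Venkatesh and C. Westerland, \emph{Homological stability for Hurwitz spaces and the Cohen--Lenstra conjecture over function fields}, Ann. of Math. 183 (2016).
\bibitem[GKRW19]{GKRW19} S. Galatius, A. Kupers and O. Randal-Williams, \emph{$E_2$-cells and mapping class groups}, Publ. Math. IH\'ES 130 (2019).
\bibitem[HA]{HA} J. Lurie, \emph{Higher Algebra}, 2017.
\bibitem[Hor17]{Hor17} G. Horel, \emph{Profinite completion of operads and the Grothendieck--Teichm\"uller group}, Adv. Math. 321 (2017).
\bibitem[IM95]{IM95} Y. Ihara and M. Matsumoto, \emph{On Galois actions on profinite completions of braid groups}, Contemp. Math. 186 (1995).
\bibitem[Kur25]{Kur25} M. Kural, \emph{The geometry of secondary terms in arithmetic statistics}, arXiv:2504.17909.
\bibitem[LL24]{LL24} A. Landesman and I. Levy, \emph{The Cohen--Lenstra moments over function fields via the stable homology of non-splitting Hurwitz spaces}, arXiv:2410.22210.
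\bibitem[LL25]{LL25} A. Landesman and I. Levy, \emph{Homological stability for Hurwitz spaces and applications}, arXiv:2503.03861.
\bibitem[Lun12]{Lun12} V. Lunts, \emph{Lefschetz fixed point theorems for Fourier--Mukai functors and DG algebras}, J. Algebra 356 (2012).
\bibitem[Ma26]{Ma26} Z. Y. Ma, \emph{Optimal homological stability: bounding secondary terms of Cohen--Lenstra moments and $S_d$-fields over $\F_q[t]$}, arXiv:2611.23721.
\bibitem[Pal01]{Pal01} J. Palmieri, \emph{Stable homotopy over the Steenrod algebra}, Mem. Amer. Math. Soc. 151 (2001).
\bibitem[Rob01]{Rob01} D. Roberts, \emph{Density of cubic field discriminants}, Math. Comp. 70 (2001).
\bibitem[RW25]{RW25} O. Randal-Williams, \emph{A chromatic approach to homological stability}, arXiv:2508.20629.
\bibitem[Sal94]{Sal94} M. Salvetti, \emph{The homotopy type of Artin groups}, Math. Res. Lett. 1 (1994).
\bibitem[SS00]{SS00} S. Schwede and B. Shipley, \emph{Algebras and modules in monoidal model categories}, Proc. London Math. Soc. 80 (2000).
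\bibitem[ST25]{ST25} A. Shankar and J. Tsimerman, \emph{Secondary terms in the counting functions of quartic fields}, preprint, 2025.
\bibitem[TT13]{TT13} T. Taniguchi and F. Thorne, \emph{Secondary terms in counting functions for cubic fields}, Duke Math. J. 162 (2013).
\bibitem[Zha13]{Zha13} Y. Zhao, \emph{On sieve methods for varieties over finite fields}, Ph.D. thesis, University of Wisconsin--Madison, 2013.
\end{thebibliography}
\end{document}
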